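# Aperiodic translational tiles with four prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenfeld and Tao asked how few prime factors the cardinality of an aperiodic translational tile can have. We show that four suffice, counted with multiplicity: every sufficiently large multiple of 27 is the cardinality of an aperiodic tile. Tileability is undecidable already for tiles whose cardinality is 27 times a prime. In the other direction, every tile of $\mathbb Z^d$ whose cardinality is a product of two distinct primes tiles periodically, and so does every tile of $\mathbb Z^3$ of prime-square cardinality.

## 1. Introduction

Let $F$ be a finite subset of an abelian group $G$. A set $A$ is a *complement* of $F$, written $F\oplus A=G$, if every element of $G$ is uniquely $f+a$ with $f\in F$ and $a\in A$. Then $F$ is a *tile*. A set or function is *periodic* if it is invariant under a subgroup of finite index. A tile is *aperiodic* if it has no periodic complement.

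**Known results.** There are no aperiodic tiles in $\mathbb Z^2$ [Bh]. Greenfeld and Tao constructed one in high dimension [GT1] and proved undecidability for tilings of periodic sets by one tile [GT2]. OpenAI then constructed an aperiodic tile in $\mathbb Z^3$ [O], and Demaine and Langerman proved that tileability in $\mathbb Z^3$ is undecidable [DL].

Question 10.4 of [GT1] asks how few prime factors the cardinality of an aperiodic tile can have. Following [TZ], we count them with multiplicity. The constructions above were not designed to control this number, and to my knowledge no small upper bound was known. The known positive results are these.

- Szegedy [Sz] proved that tiles of prime cardinality or of cardinality 4 tile periodically.
- Tan and Zhang [TZ] proved the same for twice a prime and for 9. They list products of two distinct odd primes, and squares $p^2$ with $p\ge5$, as unresolved.
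- Khetan [Kh] proved that a tile of $\mathbb Z^3$ of cardinality $p^2$ has a complement that is a finite disjoint union of sets, each with a nonzero period.

**New results.**

**Theorem A.**

1. There are $d$ and $s_0$ such that, for every integer $s\ge s_0$, there is an aperiodic tile of cardinality $27s$ in $\mathbb Z^d$.
2. No algorithm decides, given $d$ and $F\subset\mathbb Z^d$ with $|F|/27$ prime, whether $F$ tiles. The same holds when $|F|$ is a power of 3.
3. No algorithm decides, given $d$ and finitely many 27-point subsets of $\mathbb Z^d$, whether they have a common complement.

**Theorem B.** Let $p,q$ be primes.

1. Let $p\ne q$, $F\subset\mathbb Z^d$ and $|F|=pq$. Then $F$ tiles if and only if, for some $a,b\ge1$, there is a homomorphism $\pi:\mathbb Z^d\to\mathbb Z/p^a\times\mathbb Z/q^b$, injective on $F$, such that the box $[0,p^{a-1})\times[0,q^{b-1})$ is a complement of $\pi(F)$. In particular, every such tile has a periodic complement.
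2. Every tile of $\mathbb Z^3$ of cardinality $p^2$ has a periodic complement.

For tiles of finite abelian groups, the box criterion in B(1) is due to Wang and Wang [WW, Lemma 4.5]. What is new is that no periodicity is assumed.

**Corollary.** The answer to the question of Greenfeld and Tao is at most 4. It is 3 or 4 unless there is an aperiodic tile of cardinality $p^2$, with $p\ge5$, in dimension at least 4.

I do not settle that remaining prime-square case, or the case of three prime factors.

**Method.** Several ingredients of Theorem A are adapted from [GT1, GT2]: writing functional equations as tiling equations, stacking several tiles into one, and using $p$-adic digits and valuations to build a hierarchy.

The main new step is Proposition 4, which encodes an arbitrarily large system using only three $\mathbb F_3$-valued functions. Two of them are forced to be nonlinear, and this forces every possible *address* to occur. The third stores a letter of the alphabet as a linear function of the address.

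## 2. From several tiles to one

**Lemma 1.** Let $G=\mathbb Z^D/\Lambda$, and let a finite family of $n$-point subsets of $G$ be given. For every $s$ above a computable bound, one can compute $F\subset\mathbb Z^{D+1}$ with $|F|=ns$ such that:

- $F$ tiles if and only if the family has a common complement;
- if $F$ has a periodic complement, the family has a periodic common complement.

*Proof.* Lift each set to an $n$-point subset of $\mathbb Z^D$. Let $F_1$ be one of the lifts and fix $f\in F_1$. For each $\lambda$ in a basis of $\Lambda$, add the set obtained from $F_1$ by moving $f$ to $f+\lambda$. Subtracting the two tiling equations shows that a common complement is $\lambda$-invariant. So the common complements of the new family are exactly the preimages of those of the old one.

Add also the translates $F_1+e_j$ by the standard basis vectors, which does not change the common complements. Call the resulting sets $F_1,\dots,F_m$.

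Choose a word $\iota(0),\dots,\iota(s-1)$ in the letters $1,\dots,m$ such that:

- (a) every letter occurs at a position in $[s/3,2s/3]$;
- (b) for all letters $i,j$ and all $0<|h|\le2s/3$, some $t$ has $\iota(t)=i$ and $\iota(t-h)=j$.

For each such $h$ there are at least $s/6$ disjoint pairs of positions at distance $|h|$. So a uniformly random word fails with probability at most
$$m(1-1/m)^{s/3-1}+2sm^2(1-m^{-2})^{s/6},$$
which is less than 1 for large $s$. Put
$$F=\bigcup_{t=0}^{s-1}F_{\iota(t)}\times\{t\}.$$
If $K$ is a common complement, then $K\times s\mathbb Z$ is a complement of $F$.

Conversely, let $A\ni0$ be a complement of $F$. Put $K=\{x:(x,0)\in A\}$ and $Y=\bigcup_i(K+F_i)$. Fix $y\in Y$ and $t\in[s/3,2s/3]$, and let $(x',h)+F$ be the tile covering $(y,t)$. Then $|h|\le2s/3$, and $y\in(x+F_i)\cap(x'+F_j)$ for some $x\in K$ and some $i,j$. If $h\ne0$, then by (b) the tiles at $(x,0)$ and $(x',h)$ overlap. Hence $h=0$ and $y\in K+F_{\iota(t)}$.

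By (a), we get $K\oplus F_i=Y$ for every $i$. Comparing $F_1$ with $F_1+e_j$ gives $Y+e_j=Y$, so $Y=\mathbb Z^D$. Thus $K$ is a common complement, and it is periodic if $A$ is. ∎

## 3. Line systems

A *line system* consists of an integer $k\ge1$ and finitely many *rules* $(a,\mathbf v,c)$, where $a\in\mathbb F_3^k$, $\mathbf v\in\mathbb Z^4\setminus\{0\}$ and $c\in\mathbb F_3$. A *solution* is a map $\omega:\mathbb Z^4\to\{1,\dots,k\}$ such that, for every rule,
$$a_{\omega(v+\mathbf v)}=a_{\omega(v)}+c\qquad(v\in\mathbb Z^4).$$

**Proposition 2.** From a finite set of Wang tiles one can compute a line system that has no periodic solution, and that has a solution if and only if the Wang tiles tile the plane.

We describe the system using *fields*, meaning functions with values in given finite sets. We may require a field to be invariant under a given vector. We may also impose any relation among the values of the fields at $v$ and the residue $v\bmod3$.

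Such requirements form a line system, up to translation of solutions. The letters are the permitted tuples of values, including an entry $\beta\in\mathbb F_3^4$ that stands for $v\bmod 3$. Invariance of a field is expressed by rules with $c=0$, one for the indicator of each possible value. Further rules say that $\beta(v+e_i)=\beta(v)+e_i$, so that $\beta(v)=v\bmod3$ after a translation. If no tuple is permitted, use the unsolvable rule $(0,e_1,1)$.

### 3.1. A 3-adic clock

Consider eight linear forms on $\mathbb Z^2$, in four pairs:
$$x,\ x+3y;\qquad y,\ y+3x;\qquad x+y,\ x-2y;\qquad x-y,\ x+2y.$$
The letter $\ell$ will range over these forms. The two forms of a pair are congruent modulo 3, and their kernels generate $\{v:\ell(v)\equiv0\bmod3\}$. Consequently:

(∗) If a function on $\{v:\ell(v)\equiv r\bmod 3\}$ depends only on $\ell$, and also depends only on the partner of $\ell$, then it is constant.

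A *clock* consists of fields on $\mathbb Z^2$: a vector $\nu(v)\in(\mathbb Z/9)^2$ that is nonzero modulo 3, and units $\delta_\ell(v)\in(\mathbb Z/9)^\times$ that depend only on $\ell(v)$. They must satisfy:

- (K1) $\nu(v)\equiv v\pmod3$ whenever $v\notin3\mathbb Z^2$.
- (K2) If $\ell(\nu(v))$ is a unit, it equals $\delta_\ell(v)$. If $\ell(\nu(v))=3\varepsilon$ with $\varepsilon=\pm1$, then $\delta_\ell(v)\equiv\varepsilon\pmod3$.

Clocks exist. Choose a 3-adic vector $v_*\in3\mathbb Z_3^2$ with $\ell(v_*)\notin\mathbb Z$ for every $\ell$, and let $n(v)$ be the 3-adic valuation of the vector $v-v_*$. Take $\nu(v)=3^{-n(v)}(v-v_*)$, and let $\delta_\ell(v)$ be the unit part of $\ell(v-v_*)$, both modulo 9. We call this the *standard clock*.

**Lemma 3.** For every clock there is $v_1\in3\mathbb Z^2$ such that its pullback under $v\mapsto v_1+3v$ is a clock, and $\nu(v_1+(3,1))$ has first coordinate 3.

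*Proof.* For $v\notin3\mathbb Z^2$ write $\nu(v)=v+3e(v)$ with $e(v)\in\mathbb F_3^2$. By (K2) and (∗),
$$\ell(e(v))=\ell(e(v'))\quad\text{whenever }\ell(v)\equiv\ell(v')\not\equiv0\pmod3.$$
So $e$ descends to $\mathbb F_3^2\setminus\{0\}$, and there $e(v)-e(v')$ is a multiple of $v-v'$ unless $v'=-v$.

Subtract a map $v\mapsto\lambda v+b$, with $\lambda\in\mathbb F_3$, to make $e$ vanish at $(1,0)$ and $(0,1)$. The result vanishes at any point joined to two of its zeros by distinct lines that miss the origin. This gives zeros first at $(1,1),(1,2),(2,1)$, and then at $(2,2),(2,0),(0,2)$. Hence, for some $v_1\in3\mathbb Z^2$,
$$\nu(v)=(1+3\lambda)(v-v_1)\qquad(v\notin3\mathbb Z^2).$$
This proves the last assertion.

Let $3\nmid m$. The line $\ell(v-v_1)=3m$ contains a point outside $3\mathbb Z^2$, and at that point $\ell(\nu)=3m$. By (K2), $\delta_\ell\equiv m\pmod3$ on this line. Thus
$$\delta_\ell(v_1+3v)\equiv\ell(v)\pmod3\quad\text{whenever }3\nmid\ell(v).$$
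For $v\notin3\mathbb Z^2$, at least two of the four forms modulo 3 are nonzero on both $v$ and $\nu(v_1+3v)$. By (K2), each of them takes the same value on these two vectors. So $\nu(v_1+3v)\equiv v\pmod3$, which is (K1) for the pullback. The other conditions are inherited. ∎

Iterating gives maps $\theta_n(v)=v_n+3^nv$, for $n\ge0$, under which the clock pulls back to a clock. Call $L_n=\theta_n(\mathbb Z^2\setminus3\mathbb Z^2)$ its *level* $n$.

No clock is periodic. If it were invariant under $3^nN\mathbb Z^2$ with $3\nmid N$, its pullback under $\theta_n$ would agree at $(1,0)$ and $(1,N)$, contrary to (K1).

### 3.2. Proof of Proposition 2

Write points of $\mathbb Z^4$ as $(v,v')$ with $v,v'\in\mathbb Z^2$. We use these fields:

- a clock $\nu$ depending only on $v$, and a clock $\nu'$ depending only on $v'$;
- a Wang tile $T(v,v')$;
- Wang tiles $T_\ell$ depending only on $(\ell(v),v')$, and $T'_\ell$ depending only on $(v,\ell(v'))$.

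Where $\ell(\nu)$ is a unit, require $T_\ell=T$. Where $\ell(\nu)=\pm3$, require that $T_\ell$ fit to the right of $T$. Impose the same conditions on $T'_\ell$, using $\nu'$ and "above". There is no periodic solution, because no clock is periodic.

Given a Wang tiling $W$, take standard clocks and put $T=W(n(v),n(v'))$. Define $T_\ell$ by replacing $n(v)$ with the valuation of $\ell(v-v_*)$, and define $T'_\ell$ likewise. This is a solution.

Conversely, take a solution, fix $v'$, and pull back the first variable under $\theta_n$. By (∗), $T$ is constant on each set $\{\ell(v)\equiv r\bmod3\}$ with $r\ne0$. These sets overlap so as to connect $\mathbb Z^2\setminus3\mathbb Z^2$. Hence $T(\cdot,v')$ is constant on $L_n$.

Apply Lemma 3 to the pulled-back clock and take $\ell=x$. The points $v_1+(3,1)$ and $v_1+(3,0)$ lie in levels $n$ and $n+1$, and they have the same $T_\ell$. At the first point $\ell(\nu)=3$, and at the second $\ell(\nu)$ is a unit. So the tile on level $n+1$ fits to the right of the tile on level $n$.

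The same argument applies to the second variable. The values of $T$ on the sets $L_n\times L'_{n'}$ therefore form a Wang tiling of a quadrant. By compactness, the plane can be tiled. ∎

## 4. Encoding with 27-point tiles

**Proposition 4.** From a line system one can compute finitely many 27-point subsets of a group $\mathbb Z^4\times\mathbb F_3^N$ that have a common complement if and only if the system has a solution. A periodic common complement yields a periodic solution.

### 4.1. Conditions that tiles can express

Let $G=\Gamma\times\mathbb F_3^3$. We always include the tile $\{0\}\times\mathbb F_3^3$, whose complements are the graphs of maps
$$\phi=(f,g,h):\Gamma\to\mathbb F_3^3.$$
A list of 27 pairs $(\gamma_m,b_m)$ gives the set $\{(-\gamma_m,b_m)\}$. The graph of $\phi$ is a complement of this set exactly when, for every $P\in\Gamma$, the vectors $b_m+\phi(P+\gamma_m)$ are distinct.

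Write $\partial_\gamma\psi(P)=\psi(P+\gamma)-\psi(P)$. Equations and inequations between functions are required to hold at every point.

**Lemma 5.** Let $\psi=\xi\circ\phi$ for a nonzero linear form $\xi$ on $\mathbb F_3^3$, and let $c\in\mathbb F_3$. Each of the following conditions is expressed by one 27-point tile.

- (E) $\partial_\gamma\psi=c$, where $\gamma\ne0$.
- (N) $\partial_\gamma\psi\ne c$, where $\gamma$ has order 3.
- (S) $\partial_{\mathbf w}f\cdot(\partial_{\mathbf v}h-c)=0$, where $\mathbf w$ has order 3 and $\mathbf v$ has infinite order, provided that $\partial_{\mathbf v}f=\partial_{\mathbf w}h=\partial_{\mathbf w}^2f=0$.

*Proof.* For (E), use the pairs $(0,b)$ with $\xi b\ne0$ and $(\gamma,b)$ with $\xi b=-c$. The first kind fill the complement of the plane $\xi=\psi(P)$. The second kind fill the plane $\xi=\psi(P+\gamma)-c$.

For (N), use $(t\gamma,b)$ with $t\in\mathbb F_3$ and $\xi b=-tc$. These fill the three planes $\xi=\psi(P+t\gamma)-tc$, which are distinct for all $P$ exactly when (N) holds.

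For (S), use
$$\big(t\mathbf w,(b,b',t)\big)\quad(b\ne0),\qquad\big(t\mathbf w+\mathbf v,(0,b',t-c)\big),$$
with $t,b,b'\in\mathbb F_3$. The middle coordinate runs over all of $\mathbb F_3$, so we ignore it. The first kind then fill the complement of the line
$$(f(P),h(P))+\mathbb F_3\,(\partial_{\mathbf w}f(P),1).$$
The second kind fill the translate of this line by $(0,\partial_{\mathbf v}h(P)-c)$. The two lines coincide exactly when (S) holds at $P$. ∎

Say that $\psi:\Gamma\to\mathbb F_3$ is *affine along* a subgroup $V$ if $\partial_\gamma\partial_{\gamma'}\psi=0$ for all $\gamma,\gamma'\in V$. It suffices to check this on generators. In that case the slopes $\partial_\gamma\psi$, for $\gamma\in V$, are $V$-invariant and additive in $\gamma$. Affine along an element means affine along the subgroup it generates.

**Lemma 6.** Suppose that $\gamma$ has order 3 and $\partial_\gamma\psi$ omits a value. Then $\psi$ is affine along $\gamma$, and $\partial_\gamma\partial_{\gamma'}\psi=0$ whenever $\psi$ is affine along $\gamma'$. In particular, $\psi$ is affine along any subgroup generated by such elements $\gamma$.

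*Proof.* In characteristic 3 we have $\partial_\gamma^3=\partial_{3\gamma}=0$. So $\partial_\gamma\psi$ is affine along $\gamma$, and it is also affine along $\gamma'$. An affine $\mathbb F_3$-valued function that omits a value is constant. ∎

Say that $\psi$ is *one-hot* on independent elements $\gamma_1,\dots,\gamma_m$ of order 3 if
$$\partial_{\gamma_i}\psi\ne2,\qquad\partial_{\gamma_i+\gamma_j}\psi\ne2\quad(i\ne j),\qquad\partial_{\gamma_1+\dots+\gamma_m}\psi=1.$$
By Lemma 6, this says that $\psi$ is affine along their span and that, at each point, one slope $\partial_{\gamma_i}\psi$ equals 1 and the others equal 0.

### 4.2. The system

Add to the line system the trivial rules $(0,e_i,0)$ for $i=1,\dots,4$. Let $E=\mathbb F_3^k$ and
$$\Gamma=\mathbb Z^4\times E^5\times\mathbb F_3^{E},$$
with coordinates $(v,x,y,u,z,t,w)$. Denote the basis vectors of the finite part by $\mathbf x_i,\mathbf y_i,\mathbf u_i,\mathbf z_i,\mathbf t_i$ for $1\le i\le k$, and $\mathbf w_a$ for $a\in E$. Put
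$$r_i=\mathbf u_i-\mathbf t_i\quad(1\le i\le k),\qquad r'_i=\mathbf u_{i+1}-\mathbf t_i\quad(1\le i<k),$$
$$\tau_j=\mathbf z_j+\mathbf x_j-\mathbf y_j+\mathbf y_{j+1}\quad(0\le j\le k).$$
In the last formula, vectors with index $0$ or $k+1$ are zero. Impose the following conditions for all indices.

**(C1)** For each triple $(\psi,\mathbf e,b)$ among
$$(f,\mathbf y_i,0),\quad(g,-\mathbf x_i,0),\quad(f-g,\mathbf y_i+\mathbf x_i,2),\quad(f+g,\mathbf y_i-\mathbf x_i,2),$$
we have $\partial_{\mathbf e}\psi\ne b+2$ and $\partial_{\mathbf e\pm\mathbf u_i}\psi\ne b+1$.

**(C2)** Both $f$ and $g$ are $\mathbb Z^4$-invariant. The function $g$ is invariant under $\mathbf z_i,\mathbf t_i,\mathbf w_a$, and $h$ is invariant under $\mathbf w_a$.

**(C3)** The function $f$ is one-hot on $(\mathbf w_a)_{a\in E}$ and invariant under $\mathbf t_i-\sum_aa_i\mathbf w_a$.

**(C4)** The function $h-f$ is invariant under $r_i$, and $h-f-g$ is invariant under $r'_i$.

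**(C5)** The function $h$ is invariant under $\tau_0$ and one-hot on $\tau_1,\dots,\tau_k$.

**(C6)** For each rule $(a,\mathbf v,c)$, we have $\partial_{\mathbf w_a}f\cdot(\partial_{\mathbf v}h-c)=0$.

By Lemma 5, these conditions are expressed by finitely many 27-point tiles. The provisos in (S) follow from (C2) and (C3).

For $\sigma,\mu\in\mathbb F_3$, the conditions $\sigma\ne2$ and $\sigma\pm\mu\ne1$ together say that $\sigma=\mu^2$. So, by Lemma 6, (C1) says exactly that $\psi$ is affine along $\langle\mathbf e,\mathbf u_i\rangle$ and
$$\partial_{\mathbf e}\psi=(\partial_{\mathbf u_i}\psi)^2+b.\tag{1}$$

### 4.3. A solution gives a complement

Let $\omega$ be a solution. The vectors $r_i,r'_i$ are linearly independent, so we can choose linear forms $\rho_i,\rho'_i$ in the coordinates $(u,t)$ that are dual to them. Define
$$\begin{aligned}
f&=\sum_i\big(x_iu_i+x_i^2y_i+z_it_i\big)+w_z,\\
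g&=\sum_i\big(y_iu_i-x_iy_i^2\big),\\
h&=\sum_i\rho_i\cdot(x_i-z_i)+\sum_{i<k}\rho'_i\cdot(x_{i+1}+y_{i+1}-z_i)+z_{\omega(v)}.
\end{aligned}$$
Here $w_z$ is the coordinate of $w$ indexed by $z\in E$. Up to linear changes, the two cubics are those describing the Thas–Kantor ovoid of the quadric $Q(6,3)$ [Th, Ka]. We need no finite geometry.

For the four triples in (C1), the slopes $\partial_{\mathbf u_i}\psi$ are
$$x_i,\quad y_i,\quad x_i-y_i,\quad x_i+y_i.$$
Expanding modulo 3, the slopes $\partial_{\mathbf e}\psi$ are
$$x_i^2,\quad y_i^2,\quad(x_i-y_i)^2+2,\quad(x_i+y_i)^2+2.$$
Each is invariant under $\mathbf e$ and $\mathbf u_i$, so (C1) holds.

Conditions (C2) and (C3) are immediate, and (C4) holds by the choice of $\rho_i,\rho'_i$. The forms $x_i-z_i$ and $x_{i+1}+y_{i+1}-z_i$ vanish on every $\tau_j$, which gives (C5). Finally, $\partial_{\mathbf w_a}f$ is nonzero only where $z=a$, and there
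$$\partial_{\mathbf v}h=a_{\omega(v+\mathbf v)}-a_{\omega(v)}=c.$$
This gives (C6).

### 4.4. A complement gives a solution

Let $f,g,h$ satisfy (C1)–(C6).

**Step 1: slopes and addresses.** By Lemma 6, with all indices ranging freely:

- $f$ is affine along $\langle\mathbf y_i,\mathbf u_i,\mathbf t_i,\mathbf w_a\rangle$;
- $g$ is affine along $\langle\mathbf x_i,\mathbf u_i,\mathbf t_i\rangle$;
- $f\mp g$ is affine along $\langle\mathbf y_i\pm\mathbf x_i,\mathbf u_i\rangle$.

Put
$$X_i=\partial_{\mathbf u_i}f,\qquad Y_i=\partial_{\mathbf u_i}g,\qquad\alpha_i=\partial_{\mathbf t_i}f.$$
We call $\alpha(P)\in E$ the *address* of $P$. By (C3), $\partial_{\mathbf w_a}f(P)=1$ exactly when $\alpha(P)=a$.

The function $X_i$ is invariant under all $\mathbf y_j$. The function $Y_i$ is invariant under all the other basis vectors of $\Gamma$. Since $X_i-Y_i$ is invariant under $\mathbf x_j+\mathbf y_j$,
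$$K_{ij}:=\partial_{\mathbf x_j}X_i=\partial_{\mathbf y_j}Y_i.$$
These two expressions together show that $K_{ij}$ is constant on $\Gamma$.

**Step 2: $K_{ii}\ne0$.** Suppose that $K_{ii}=0$. Work on one coset of $\langle\mathbf x_i,\mathbf y_i\rangle$, with coordinates $x,y$. There $X_i$ and $Y_i$ are constant. By (1), the four slopes $\partial_{\mathbf e}\psi$ are constants $c_1,\dots,c_4$, with sum
$$X_i^2+Y_i^2+(X_i-Y_i)^2+(X_i+Y_i)^2+4=1.$$
The first two slopes give $f=A(x)+c_1y$ and $g=B(y)-c_2x$. The third shows that $A$ and $B$ have constant increments $A'$ and $B'$. Then
$$c_3=A'-B'+c_1+c_2,\qquad c_4=-A'+B'+c_1+c_2.$$
So $c_1+c_2+c_3+c_4=3(c_1+c_2)=0$, a contradiction.

**Step 3: $X_i$ is invariant under $\mathbf z_j$.** Since $g$ is $\mathbf z_j$-invariant, the function
$$\Delta=\partial_{\mathbf z_j}f=\partial_{\mathbf z_j}(f\pm g)$$
is affine along each of $\mathbf y_i$, $\mathbf y_i+\mathbf x_i$ and $\mathbf y_i-\mathbf x_i$. On a coset of $\langle\mathbf x_i,\mathbf y_i\rangle$, take coordinates $m,n$ along the last two vectors. Then $\Delta$ is an affine function plus $\lambda mn$. It is also affine along their sum $2\mathbf y_i$, so $\lambda=0$. Hence $\partial_{\mathbf y_i}\Delta$ is constant on the coset.

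By Step 1, $\varepsilon=\partial_{\mathbf z_j}X_i$ is constant on the coset too. By (1),
$$\partial_{\mathbf y_i}\Delta=(X_i+\varepsilon)^2-X_i^2=2\varepsilon X_i+\varepsilon^2.$$
By Step 2, $X_i$ is not constant on the coset. So $\varepsilon=0$.

**Step 4: every address occurs.** By (C4), $h$ is affine along each $r_i$ and each $r'_i$, with slopes
$$\partial_{r_i}h=X_i-\alpha_i,\qquad\partial_{r'_i}h=X_{i+1}+Y_{i+1}-\alpha_i.$$
By (C5) and Lemma 6, these slopes are invariant under every $\tau_j$.

Set $K_{i,0}=K_{i,k+1}=0$. Steps 1 and 3 give $\partial_{\tau_j}X_i=K_{ij}$ and $\partial_{\tau_j}(X_i+Y_i)=K_{i,j+1}$. Therefore, for $0\le j\le k$,
$$\partial_{\tau_j}\alpha_i=K_{ij}\quad(i\le k),\qquad K_{ij}=K_{i+1,j+1}\quad(i<k).$$
So $K$ is constant along diagonals. Every diagonal other than the main one meets column $0$ or column $k+1$, and therefore vanishes. Thus $K=\kappa I$, and $\kappa=\pm1$ by Step 2. It follows that
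$$\alpha\Big(P+\kappa\sum_{j=1}^ka_j\tau_j\Big)=\alpha(P)+a\qquad(a\in E).$$

**Step 5: decoding.** Choose $P_0$ with address $0$ and put $P_a=P_0+\kappa\sum_ja_j\tau_j$. By (C2), every point of $P_a+\mathbb Z^4$ has address $a$.

For $v\in\mathbb Z^4$, let $\omega(v)$ be the unique $j\ge1$ with $\partial_{\tau_j}h(P_0+v)=1$. By (C5),
$$h(P_a+v)=h(P_0+v)+\kappa\,a_{\omega(v)}.$$
Condition (C6) for the trivial rules shows that $h(P_0+v)$ is independent of $v$. For any rule $(a,\mathbf v,c)$, condition (C6) at $P_a+v$ then gives
$$a_{\omega(v+\mathbf v)}-a_{\omega(v)}=\kappa c.$$
So $v\mapsto\omega(\kappa v)$ is a solution. If the graph of $\phi$ is periodic, then $\phi$ is invariant under $M\mathbb Z^4$ for some $M\ge1$, and so is this solution. This proves Proposition 4. ∎

### 4.5. Proof of Theorem A

Apply Propositions 2 and 4 to a set of Wang tiles, and then apply Lemma 1 with $n=27$.

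For a single Wang tile with four equal edges, we obtain an aperiodic tile of cardinality $27s$ for every large $s$, in a fixed dimension. This proves (1).

Wang tileability is undecidable [Be]. Taking $s$ to be a prime, or a power of 3, above the computable bound proves (2). The lifted family $F_1,\dots,F_m$ in the proof of Lemma 1 proves (3). ∎

## 5. Two prime factors

Let $F\subset\mathbb Z^d$ and $n=|F|=pq$, where for now $p=q$ is allowed. Write $\zeta_p=e^{2\pi i/p}$. Call a pair of homomorphisms $\xi,\eta:\mathbb Z^d\to\mathbb C^\times$ *good* if, for all integers $i,j$ with $p\nmid i$ and $q\nmid j$,
$$\sum_{f\in F}\xi(f)^i=\sum_{f\in F}\eta(f)^j=\sum_{f\in F}\xi(f)^i\eta(f)^j=0.$$

**Lemma 7.** If there is a good pair, then the box criterion of Theorem B(1) holds. That criterion gives a periodic complement.

*Proof.* Laurent monomials separate finitely supported measures on $(\mathbb C^\times)^2$. So goodness is equivalent to two properties of the multiset $\{(\xi(f),\eta(f)):f\in F\}$:

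- its marginals are invariant under multiplication by $\zeta_p$ and by $\zeta_q$, respectively;
- its mixed difference under $(\zeta_p,1)$ and $(1,\zeta_q)$ vanishes.

These properties persist when we compose $\xi$ and $\eta$ with homomorphisms fixing $\zeta_p$ and $\zeta_q$, respectively. The finitely generated group $\langle\xi(\mathbb Z^d),\zeta_p\rangle$ retracts onto its $p$-primary torsion subgroup, which is cyclic. The same holds for $\eta$ and $q$. We may therefore regard $(\xi,\eta)$ as a map $\pi$ into $\mathbb Z/p^a\times\mathbb Z/q^b$.

Let $B$ be the box, which is the standard complement of Coven and Meyerowitz [CM]. A character $(i,j)$ sums to zero on $B$ if $i$ is a nonzero multiple of $p$ or $j$ is a nonzero multiple of $q$. Every other nontrivial character sums to zero on the multiset $\pi(F)$. Since $|F||B|=p^aq^b$, the convolution of $\pi(F)$ with $1_B$ equals 1. This is the criterion, and it makes $\pi^{-1}(B)$ a periodic complement of $F$. ∎

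Now let $F\oplus A=\mathbb Z^d$, with $0\in F$ and $0\in A$. For an integer $s$, put $F_s=\sum_{f\in F}\delta_{sf}$. We use two facts, valid whenever $\gcd(s,n)=1$.

- (D1) $F_s*1_A=1$.
- (D2) $F_{q^es}*1_A\equiv0\pmod q$ for $e\ge1$, and likewise for $p$.

For $s>0$, (D1) is the dilation lemma; see [TZ, Lemma 2.8]. The reflected tile has the same difference set, so $F_{-s}*1_A\le1$, and convolving with $F_1$ forces equality. Fact (D2) follows from (D1) and the congruence $F_{q^es}\equiv F_s^{*q^e}\pmod q$.

### 5.1. Proof of Theorem B(1)

Let $p\ne q$. By Lemma 7 it suffices to find a good pair. Put
$$\Lambda=\{\lambda\in\mathbb Z:q\mid\lambda,\ p\nmid\lambda\},\qquad M=\{\mu\in\mathbb Z:p\mid\mu,\ q\nmid\mu\}.$$

**Step 1: rectangles.** For $\lambda\in\Lambda$, $\mu\in M$ and $x\in\mathbb Z^d$, let
$$R(x)=\{(f,f')\in F^2:x-\lambda f-\mu f'\in A\}.$$
Since $\lambda+\mu$ is coprime to $n$, (D1) shows that $R(x)$ has exactly one diagonal element. By (D2), each $f'$ has a multiple of $q$ partners $f$, and each $f$ has a multiple of $p$ partners $f'$. Hence $|R(x)|\ge n$. But $\sum_{f\in F}|R(x-f)|=n^2$, so $|R(x)|=n$ for every $x$.

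The first projection of $R(x)$ has at least $q$ elements, each with at least $p$ partners, so it has exactly $q$. Similarly the second projection has exactly $p$. Thus
$$R(x)=S\times S',\qquad|S|=q,\quad|S'|=p,\quad|S\cap S'|=1.\tag{2}$$

**Step 2: two crossing families.** Let $K$ be the set of points reachable from $0$, within $A$, by steps $\lambda(f_1-f_2)$ with $\lambda\in\Lambda$ and $f_1,f_2\in F$. Define $L$ in the same way using $M$.

Suppose that $x$, $x+\lambda(f_1-f_2)$ and $x+\mu(f_3-f_4)$ lie in $A$. Applying (2) at $x+\lambda f_1+\mu f_3$ shows that the fourth vertex of this parallelogram lies in $A$. Induction along two paths now gives $K+L\subset A$.

Let $\mathcal K$ be the family of nonempty sets $\{f\in F:x-\lambda f\in K\}$, with $x\in\mathbb Z^d$ and $\lambda\in\Lambda$. Let $\mathcal L$ be the corresponding family of sets $\{f\in F:y-\mu f\in L\}$.

By the definition of $K$, a member of $\mathcal K$ equals $\{f:x-\lambda f\in A\}$, so it has at least $q$ elements. Likewise a member of $\mathcal L$ has at least $p$. Their product lies in $R(x+y)$, and by (2) it equals $R(x+y)$. So members of $\mathcal K$ have size $q$, members of $\mathcal L$ have size $p$, and each member of $\mathcal K$ meets each member of $\mathcal L$ exactly once.

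Let $V,V'\subset\mathbb C^F$ be the spans of the indicators of the two families. By bilinearity,
$$\sum_Fbb'=\frac1n\Big(\sum_Fb\Big)\Big(\sum_Fb'\Big)\qquad(b\in V,\ b'\in V').\tag{3}$$

**Step 3: characters.** We use annihilator ideals, in the spirit of Kari and Szabados [KS]. In $\mathbb C[\mathbb Z^d]$, let $I=\{e:e*1_K=0\}$, and let $J$ be the ideal generated by the $F_\lambda$ with $\lambda\in\Lambda$. We claim that $I+J$ is a proper ideal.

The function $\psi=F_p*1_A-1$ is bounded, and it is at least 1 on $A$ by (D2). By Step 1, $F_\lambda*\psi=0$ for all $\lambda\in\Lambda$. Since $\Lambda=-\Lambda$, we get $\sum_xb(x)\psi(x)=0$ for every $b\in J$.

Suppose that $\delta_0-e\in J$ for some $e\in I$, supported in $[-r,r]^d$. Put $K_N=K\cap[-N,N]^d$. The function $e*1_{K_N}$ vanishes outside $[-N-r,N+r]^d$, and inside that box it equals $-e*1_{K_{N+2r}\setminus K_N}$. So, for a constant $C$ independent of $N$,
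$$|K_N|\le\sum_x1_{K_N}(x)\psi(x)=\sum_x(e*1_{K_N})(x)\psi(x)\le C\big(|K_{N+2r}|-|K_N|\big).$$
Since $0\in K$, this forces $|K_N|$ to grow exponentially, which is impossible. The claim follows.

By the Nullstellensatz, some homomorphism $\chi:\mathbb Z^d\to\mathbb C^\times$ satisfies $\sum_xb(x)\chi(x)=0$ for all $b\in I+J$. Fix $\lambda\in\Lambda$. If a vector $(b_f)$ sums to zero on every member of $\mathcal K$, then $\sum_fb_f\delta_{\lambda f}\in I$, and so $\sum_fb_f\chi(f)^\lambda=0$. Hence $\chi^\lambda|_F\in V$. Its sum over $F$ is zero, because $F_\lambda\in J$.

Symmetrically, there is $\chi'$ such that $(\chi')^\mu|_F$ lies in $V'$ and has sum zero for every $\mu\in M$. By (3), the pair $(\chi^q,(\chi')^p)$ is good. ∎

### 5.2. Proof of Theorem B(2)

Let $d=3$ and $p=q$. Choose an ergodic invariant probability measure on the space of indicators $a$ of complements of $F$. We use the following result.

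> **[TZ, Theorem 1.2].** If the spectral measure of $a\mapsto a(0)$ is supported on finitely many torsion translates of one-dimensional subtori, then $F$ has a periodic complement.

Let $Z$ be the set of unitary characters $\theta$ with $\sum_f\theta(f)^i=0$ for all $i$ prime to $p$. By (D1), the spectral measure of $a(0)-p^{-2}$ is supported on $Z$.

A character $\theta$ lies in $Z$ exactly when the multiset $\theta(F)$ is $\zeta_p$-invariant. Equivalently, $F$ can be enumerated as $(f_{j,t})_{0\le j,t<p}$ with $\theta(f_{j,t}-f_{j,0})=\zeta_p^t$. So $Z$ is a finite union of cosets $\theta H^\perp\subset(pH)^\perp$, where $H\ne0$ is generated by the differences $f_{j,t}-f_{j,0}$. If every such $H$ has rank at least 2, the quoted theorem applies.

Otherwise $H=\mathbb Z\mathbf h$ for some $\theta\in Z$. Then $\theta(\mathbf h)$ has order $p$, and every homomorphism whose value at $\mathbf h$ has order $p$ sums to zero on $F$. For $\eta\in Z$, let $o(\eta)$ be the order of $\eta(\mathbf h)$. There are three cases.

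- **Some $o(\eta)$ is infinite or prime to $p$.** Since $\mathbb C^\times$ is divisible, it has an endomorphism that fixes $\zeta_p$ and kills $\eta(\mathbf h)$. After composing $\eta$ with it, the pair $(\theta,\eta)$ is good.
- **Some $o(\eta)$ is finite and divisible by $p^2$.** Put $\xi=\eta^{o(\eta)/p}$. Then $\xi(\mathbf h)$ has order $p$. For $p\nmid j$, the product $\xi^i\eta^j$ is a power of $\eta$ with exponent prime to $p$. So $(\xi,\eta)$ is good.
- **Every $o(\eta)$ is finite and divisible by $p$ exactly once.** The values $\eta(\mathbf h)$ form a finite union of cosets of closed subgroups of the circle. They are all torsion, so there are finitely many of them. Choose $m$ such that $\eta(m\mathbf h)$ has order $p$ for every $\eta\in Z$. Then $\sum_{t=0}^{p-1}\eta(tm\mathbf h)=0$ on $Z$. Hence $\sum_{t=0}^{p-1}a(tm\mathbf h)=1/p$ almost surely, which is impossible for an integer.

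So there is a good pair, and Lemma 7 completes the proof. ∎

The Corollary follows from Theorems A and B, together with the prime and four-point cases [Sz] and the nine-point case [TZ].
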